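# Unconditional global well-posedness for an ideal fluid beneath an elastic beam or a damped plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an irrotational ideal fluid of infinite depth beneath a linearly elastic beam or plate with structural damping $\gamma\ge0$. The data are arbitrary finite-energy states, periodic or on the whole space. For a two-dimensional fluid we prove global well-posedness for every $\gamma\ge0$. Uniqueness holds among all finite-energy weak solutions, the flow is Lipschitz uniformly as $\gamma\downarrow0$, and the vanishing damping limit is strong. For a three-dimensional fluid we prove unconditional global well-posedness for every $\gamma>0$, although the initial surface need not be Lipschitz. We also construct global weak solutions in three dimensions for $\gamma=0$.

## 1. Introduction

Let $\mathbb M$ be $\mathbb R^d$ or $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with $d\in\{1,2\}$. The fluid fills the $(d+1)$-dimensional domain $\Omega=\{(x,y)\in\mathbb M\times\mathbb R:y<\eta(t,x)\}$ and has velocity potential $\Psi$. Its pressure $P$ drives the surface through $\eta_{tt}-\gamma\Delta\eta_t+\Delta^2\eta=P$.

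Let $\psi=\Psi|_{y=\eta}$ and let $G(\eta)$ be the Dirichlet–Neumann operator. The normalized equations are
$$
\eta_t=h,\qquad u_t-\gamma\Delta h+(1+\Delta^2)\eta+N=0,\qquad h=G(\eta)\psi,\quad u=\psi+h, \tag{1}
$$
$$
N=\frac12|\nabla\psi|^2-\frac{(h+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}. \tag{2}
$$

### Previous results

The best results known to me are the following.

- **$\mathbb M=\mathbb R$, $\gamma>0$.** Wang and Yang [WY] prove global well-posedness for $(\eta,\psi)\in H^2\times(\dot H^{1/2}\cap\dot H^1)$. Their uniqueness class requires extra regularity, including $\eta\in L^2_tH^3$. Their estimates are not shown to be uniform as $\gamma\downarrow0$.
- **$\mathbb M=\mathbb R$, $\gamma=0$.** Alazard, Shao and Yang [ASY] prove global well-posedness, with continuous dependence and propagation of regularity, for $(\eta,u)\in H^2\times L^2$. This is a proper subspace of the finite-energy states. Their uniqueness class requires $(\eta,u)\in L^4_t(W^{2,\infty}\times L^\infty)$.
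- **$\mathbb M=\mathbb T$, $\gamma=0$.** Alazard, Kukavica and Tuffaha [AKT] construct global weak solutions, without uniqueness. They remark that their result could be extended to $d=2$ if $\Delta^2$ were replaced by $\Delta^{2+\varepsilon}$.
- **$d=2$.** Kukavica and Tuffaha [KT] obtain local solutions for much smoother data, in a periodic channel and with vorticity. I know of no global result for large data.

### Finite-energy states and weak solutions

We write $\|\cdot\|$ for $L^2$ norms and identify symbols with their Fourier multipliers. On the torus, integrals in $\xi$ are sums. Set
$$a(\xi)=\frac{|\xi|}{1+|\xi|},\qquad b(\xi)=(1+|\xi|^4)^{1/2}.$$
Let $\mathcal U=L^2+\dot H^{1/2}$, taken modulo constants, with norm $\|u\|_{\mathcal U}=\|a^{1/2}u\|$. A *state* is a real pair $(\eta,u)\in\mathcal E=H^2\times\mathcal U$. We identify it with
$$Z=(Z_1,Z_2)=(b\eta,\,a^{1/2}u)\in L^2\times L^2,$$
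where $Z_2$ has mean zero on the torus.

The function $\eta$ is bounded and continuous. Let $\mathcal D=\{\Theta\in H^1_{\rm loc}(\Omega):\nabla\Theta\in L^2(\Omega)\}$. Each $\Theta\in\mathcal D$ has a trace along vertical lines,
$$
\theta(x)=\Theta(x,-\ell)+\int_{-\ell}^{\eta(x)}\Theta_y\,dy,\qquad \ell>\|\eta\|_\infty. \tag{3}
$$
Define the kinetic and total energies by
$$
\mathcal K(\eta,u)=\min_{\Theta\in\mathcal D}\tfrac12\big(\|\nabla\Theta\|^2+\|u-\theta\|^2\big),\qquad E=\tfrac12\|b\eta\|^2+\mathcal K. \tag{4}
$$
Let $\Psi$ be the minimizer, $\psi$ its trace, and $h=u-\psi$. By Lemma 1, $\Psi$ is harmonic with flux $h=G(\eta)\psi$. Thus $E$ is the physical energy, and $\mathcal E$ consists of all finite-energy states. As in [AKT], we define $N$ for every state by
$$
N=\operatorname{div}_x\int_{-\infty}^{\eta}\Psi_y\nabla_x\Psi\,dy. \tag{5}
$$

A *weak solution* on $[0,T]$ is a weakly continuous map $Z:[0,T]\to\mathcal E$ such that, in distributions,
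$$\eta_t=h,\qquad \nabla\big(u_t-\gamma\Delta h+b^2\eta+N\big)=0.$$
The gradient only removes Bernoulli's constant. No energy inequality or additional regularity is assumed.

### Main result

**Theorem.** Let $Z_0\in\mathcal E$ be arbitrary.

**(A)** Suppose that $d=1$ and $\gamma\ge0$, or that $d=2$ and $\gamma>0$. There is a global weak solution with $Z(0)=Z_0$. On every interval $[0,T]$ it is the only weak solution with this datum. It is bounded and continuous from $[0,\infty)$ to $\mathcal E$, and
$$
E(t)+\gamma\int_s^t\|\nabla h\|^2\,d\tau=E(s),\qquad 0\le s\le t, \tag{6}
$$
with the integral omitted if $\gamma=0$. For $\|Z_0\|,\|\tilde Z_0\|\le M$,
$$
\sup_{0\le t\le T}\|Z(t)-\tilde Z(t)\|\le C(M,T,\gamma)\,\|Z_0-\tilde Z_0\|. \tag{7}
$$
For every $t>0$ we have $\nabla\psi\in L^2$, and (2) holds.

**(B)** If $d=1$, the constant in (7) is uniform for $\gamma$ in any interval $[0,\gamma_0]$. As $\gamma\downarrow0$, the solutions with datum $Z_0$ converge in $C([0,T];\mathcal E)$ to the undamped solution.

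**(C)** If $\gamma>0$, then $\|Z(t)\|_{H^\sigma}\le C(1+t^{-\sigma/2})$ for $0\le\sigma<3/4$ and all $t>0$. In particular, the surface is $C^1$ for $t>0$. On $\mathbb T^d$, $(\eta,u)$ converges exponentially in $\mathcal E$ to $(\bar\eta_0,0)$, where $\bar\eta_0$ is the mean of $\eta_0$.

**(D)** If $d=2$ and $\gamma=0$, there is a global weak solution with datum $Z_0$ and $E(t)\le E(0)$.

I do not prove uniqueness in case (D).

**What is new.** On the line, $(\eta,u)\mapsto(\eta,\psi)$ identifies $\mathcal E$ with the phase space of [WY], and is bi-Lipschitz on bounded sets. One direction is Lemma 5 below. The other is [WY, Lemma 3.2], which states that, for surfaces bounded in $H^2$,
$$\|G(\eta)\psi\|\le C\|\psi_x\|,\qquad \|(G(\eta)-G(\tilde\eta))\psi\|\le C\|\eta-\tilde\eta\|_{H^2}\|\psi_x\|.$$
The theorem therefore extends the well-posedness result of [WY] to zero damping, to periodic surfaces, and, with damping, to three-dimensional fluids. It removes the auxiliary uniqueness conditions of both [WY] and [ASY]. It also shows that the weak solutions of [AKT] are unique and conserve energy, and extends their existence theorem to $d=2$.

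**Methods and credit.** The variable $u$ and the Schrödinger character of (1) come from [ASY]. The three-dimensional results rest on a boundary-layer estimate valid for every continuous graph (Lemma 2). It is a bulk form of the slope-independent Rellich inequalities of [AA], proved by translations in the spirit of [Sa]. Section 3 uses standard semilinear parabolic techniques [He]. For $d=1$, Cauchy's formula isolates the singular part of the nonlinearity. One normal form step [Sh] then replaces both damping and Strichartz estimates. The use of normal forms for unconditional uniqueness follows [BIT, GKO].

Constants $C$ may depend on a bound $M$ for the states involved and on an upper bound for $\gamma$.

## 2. The fluid at a fixed time

**Lemma 1.** Let $\|\eta\|_\infty<\ell$.

(i) The minimizer in (4) exists, is unique, and is linear in $u$. Moreover, $C_\ell^{-1}\|u\|_{\mathcal U}^2\le\mathcal K\le C_\ell\|u\|_{\mathcal U}^2$, and
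$$
\int_\Omega\nabla\Psi\cdot\nabla\Theta=\langle h,\theta\rangle\qquad\text{for all }\Theta\in\mathcal D\text{ with }\theta\in L^2. \tag{8}
$$
Among $\Psi\in\mathcal D$ with $h=u-\psi\in L^2$, the minimizer is characterized by (8) for $\Theta\in C_c^\infty(\mathbb M\times\mathbb R)$.

(ii) The map $Z\mapsto(1_\Omega\nabla\Psi,h)\in L^2(\mathbb M\times\mathbb R)\times L^2(\mathbb M)$ preserves both weak and strong convergence of sequences.

*Proof.* (i) Write $u=f+g$ with $g=1_{|D|>1}u$, so that $\|f\|_{\dot H^{1/2}}+\|g\|\le C\|u\|_{\mathcal U}$. The competitor $\Theta=e^{-|y||D|}f$ satisfies $\|\nabla\Theta\|+\|\theta-f\|\le C_\ell\|f\|_{\dot H^{1/2}}$. This gives the upper bound.

For any competitor, the half-space trace inequality gives $\|\Theta(\cdot,-\ell)\|_{\dot H^{1/2}}\le\|\nabla\Theta\|$. By (3),
$$\|u\|_{\mathcal U}\le\|u-\theta\|+(1+\sqrt{2\ell})\|\nabla\Theta\|,$$
which gives the lower bound. Also by (3), the square-integrable pairs $(\nabla\Theta,u-\theta)$ form a closed affine subspace of $L^2\times L^2$. Orthogonal projection gives existence, uniqueness, linearity and the characterization (8).

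It remains to show that smooth test functions suffice. If $\theta\in L^2$, then $\|\Theta(\cdot,y)\|=o(|y|^{1/2})$ as $y\to-\infty$, because $\Theta_y\in L^2$. Cutting off in $y$ therefore approximates $\Theta$ by elements of $H^1(\Omega)$ in the norm $\|\nabla\Theta\|+\|\theta\|$. Restrictions of $C_c^\infty$ functions are dense in $H^1(\Omega)$: cut off, translate upward, and mollify. Finally, the trace (3) is continuous from $H^1(\Omega)$ to $L^2$.

(ii) Let $Z_n\rightharpoonup Z$. Then $\eta_n\to\eta$ locally uniformly, and we can choose representatives with $u_n\rightharpoonup u$ in $L^2_{\rm loc}$. By (i) and (3), along a subsequence $h_n\rightharpoonup h^*$ in $L^2$ and $\Psi_n\rightharpoonup\Psi^*$ in $H^1_{\rm loc}(\Omega)$. Hence $1_{\Omega_n}\nabla\Psi_n\rightharpoonup1_\Omega\nabla\Psi^*$.

Passing to the limit in (3) shows that $\Psi^*$ has trace $u-h^*$. Identity (8) passes to the limit for $\Theta\in C_c^\infty$. So $\Psi^*=\Psi$ and $h^*=h$.

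For strong convergence, linearity and the uniform bound in (i) reduce us to the case $u_n=u\in L^2$. Taking $\Theta=\Psi_n$ in (8) gives
$$2\mathcal K(\eta_n,u)=\langle h_n,u\rangle\to\langle h,u\rangle=2\mathcal K(\eta,u).$$
Weak convergence and convergence of norms imply strong convergence. ∎

Consequently $E$ is continuous and sequentially weakly lower semicontinuous. A set of states is bounded exactly when $E$ is bounded on it. By (5), the map $N:\mathcal E\to H^{-3}$ is continuous and bounded on bounded sets.

**Lemma 2.** For every state and every $s>0$,
$$I(s):=\int_{\{\eta-s<y<\eta\}}|\nabla\Psi|^2\le4s\|h\|^2.$$

*Proof.* Put $\Psi^s(x,y)=\Psi(x,y-s)$ and $\Theta=\Psi-\Psi^s$. The trace is $\theta=\int_{\eta-s}^\eta\Psi_y\,dy$, so $\|\theta\|^2\le sI(s)$. By (8),
$$I(s)=\|\nabla\Psi\|^2_{L^2(\Omega)}-\|\nabla\Psi^s\|^2_{L^2(\Omega)}\le2\int_\Omega\nabla\Psi\cdot\nabla\Theta=2\langle h,\theta\rangle\le2\|h\|\sqrt{sI(s)}.\qquad∎$$

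### Smooth states

Call a state *smooth* if $\eta,u\in\bigcap_kH^k$. Frequency truncation shows that smooth states are dense in $\mathcal E\cap H^\sigma$ for $\sigma\ge0$. For a smooth state, $\nabla\Psi\in H^k(\Omega)$ and $\psi,h\in H^k$ for all $k$. This is standard elliptic regularity: flatten the graph and take tangential difference quotients in (8).

Write $(V,\beta)=\nabla\Psi|_{y=\eta}$. The chain rule, and Lemma 2 with $s\to0$, give
$$
h=\beta-V\cdot\nabla\eta,\qquad\nabla\psi=V+\beta\nabla\eta,\qquad\|(V,\beta)\|\le2\|h\|. \tag{9}
$$
The right side of (2) equals $\frac12(|V|^2+\beta^2)-\beta h$.

Let $R(X)=X_{d+1}X-\frac12|X|^2e_{d+1}$. The field $R(\nabla\Psi)$ is divergence free. Hence, for bounded Lipschitz $\varphi$,
$$
\int_{\mathbb M}\Big(\tfrac12(|V|^2+\beta^2)-\beta h\Big)\varphi|_{y=\eta}\,dx=-\int_\Omega R(\nabla\Psi)\cdot\nabla\varphi. \tag{10}
$$
Taking $\varphi$ independent of $y$ shows that (2) and (5) agree. By (9), $\|N\|_{L^1}\le4\|h\|^2$.

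### The semilinear form of the equations

Set
$$
\rho=h-au=(1+|D|)^{-1}(h-|D|\psi),\qquad\omega=a^{1/2}b,\qquad\vartheta=a^{1/2}|\xi|^2/b\in[0,1]. \tag{11}
$$
Then (1) becomes $Z_t=LZ+\mathcal F(Z)$, where
$$
L=\omega\begin{pmatrix}0&1\\-1&-\gamma\vartheta\end{pmatrix},\qquad
\mathcal F(Z)=\begin{pmatrix}b\rho\\a^{1/2}(\gamma\Delta\rho-N)\end{pmatrix}.
$$
The semigroup $S(t)=e^{tL}$ is contractive on every $H^s$. The map $\mathcal F:\mathcal E\to H^{-3}$ is continuous and bounded on bounded sets. A weakly continuous $Z$ is bounded and measurable, so it is a weak solution if and only if
$$
Z(t)=S(t)Z(0)+\int_0^tS(t-s)\mathcal F(Z(s))\,ds. \tag{12}
$$

**Lemma 3.** Let $\|Z\|,\|\tilde Z\|\le M$. Then
$$
\|N\|_{H^{-5/4}}\le C\|h\|^2,\qquad\|\mathcal F(Z)\|_{H^{-5/4}}\le C. \tag{13}
$$
If also $Z,\tilde Z\in H^{1/8}$, then
$$
\|h-\tilde h\|\le C\big(\|u-\tilde u\|_{\mathcal U}+\|\nabla(\eta-\tilde\eta)\|_\infty\big), \tag{14}
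$$
$$
\|\psi-\tilde\psi\|_{\dot H^{1/2}}+\|\mathcal F(Z)-\mathcal F(\tilde Z)\|_{H^{-13/8}}\le C\big(1+\|Z\|_{H^{1/8}}\big)\|Z-\tilde Z\|_{H^{1/8}}. \tag{15}
$$
The constants do not depend on the slopes of the surfaces.

*Proof.* By density and Lemma 1, it suffices to treat smooth states. Since $d\le2$, we have $L^1\subset H^{-5/4}$, $L^{8/5}\subset H^{-1/4}$ and $H^1\subset L^8$. The first embedding bounds $N$. By (9),
$$\|\nabla\psi\|_{H^{-1/4}}\le\|V\|+C\|\beta\|\,\|\nabla\eta\|_{L^8}\le C.$$
Thus $\|\rho\|_{H^{3/4}}\le C$, which proves (13).

For the differences, flatten the domain. For $z<0$, put
$$v(x,z)=\Psi(x,\eta(x)+z),\qquad D_\eta=(\nabla_x-\nabla\eta\,\partial_z,\ \partial_z),\qquad X=D_\eta v.$$
So $X$ is $\nabla\Psi$ in the new coordinates, and the Jacobian is one. Let $k=\nabla(\eta-\tilde\eta)$ and $p=v-\tilde v$. Then
$$
D_{\tilde\eta}=D_\eta+(k\partial_z,0),\qquad D_\eta p=X-\tilde X+(k\tilde v_z,0). \tag{16}
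$$
Suppose first that $u=\tilde u$, so that $p$ has trace $\tilde h-h$. Test both versions of (8) with $p$ and subtract:
$$\|X-\tilde X\|^2+\|h-\tilde h\|^2=\int\tilde X\cdot(kp_z,0)-\int(X-\tilde X)\cdot(k\tilde v_z,0)\le2\|k\|_\infty\|\tilde X\|\,\|X-\tilde X\|.$$
Here we used that $p_z$ is the last component of $X-\tilde X$. By linearity in $u$ and Lemma 1, in general
$$\|X-\tilde X\|+\|h-\tilde h\|\le C\delta,\qquad\delta:=\|u-\tilde u\|_{\mathcal U}+\|k\|_\infty.$$
This proves (14). With $A=1+\|\nabla\eta\|_\infty$, identity (16) and the trace inequality give
$$\|\psi-\tilde\psi\|_{\dot H^{1/2}}\le\|\nabla p\|\le CA\delta,\qquad\text{so}\qquad\|\rho-\tilde\rho\|_{H^{1/2}}\le CA\delta.$$

To estimate $N-\tilde N$, let $\|\phi\|=1$ with $\hat\phi$ supported in $|\xi|\le\lambda$, where $\lambda\ge1$. Put $\varphi(x,z)=\phi(x)(1+\lambda z)_+$. Bernstein's inequality gives $|\nabla\varphi|\le C\lambda^2$. By (10),
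$$\langle\tilde N-N,\phi\rangle=\int\big(R(X)-R(\tilde X)\big)\cdot D_\eta\varphi-\int R(\tilde X)\cdot(k\varphi_z,0).$$
The integrands are supported in $-1/\lambda<z<0$. By Lemma 2, $X$ and $\tilde X$ have $L^2$ norm at most $C\lambda^{-1/2}$ there. Hence
$$|\langle N-\tilde N,\phi\rangle|\le CA\delta\lambda^{3/2}.$$
Summing over dyadic $\lambda$ gives $\|N-\tilde N\|_{H^{-13/8}}\le CA\delta$. Since $\|\nabla\eta\|_\infty\le C\|Z\|_{H^{1/8}}$ and $\delta\le C\|Z-\tilde Z\|_{H^{1/8}}$, (15) follows. ∎

## 3. Positive damping

We prove (A) and (C) for $\gamma>0$ and $d\in\{1,2\}$. Constants are uniform for $\gamma$ in compact subsets of $(0,\infty)$.

For $|\xi|\ge1$ we have $\vartheta\ge1/2$ and $\omega\ge|\xi|^2/2$. The matrices $L/\omega$ then lie in a compact set of matrices whose eigenvalues have negative real part. Hence $|e^{tL(\xi)}|\le Ce^{-t|\xi|^2/C}$ there, and
$$
\|S(t)\|_{H^s\to H^{s+r}}\le Ct^{-r/2},\qquad 0<t\le1,\quad r\ge0. \tag{17}
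$$

**Step 1: local existence and unconditional uniqueness.** Let $T\le1$, and let $\Gamma(Z)$ be the right side of (12) with datum $Z_0$. Suppose only that $Z$ is measurable and that $\|Z_0\|,\|Z(t)\|\le M$. By (13) and (17), for $0\le\sigma<3/4$,
$$
\|\Gamma(Z)(t)-S(t)Z_0\|_{H^\sigma}\le Ct^{3/8-\sigma/2},\qquad\|\Gamma(Z)(t)\|_{H^\sigma}\le C_\sigma t^{-\sigma/2}. \tag{18}
$$
The Duhamel term is continuous in $H^{-3}$ and bounded in $H^{1/2}$. Thus $\Gamma(Z)\in C([0,T];\mathcal E)$.

Let $\mathcal B$ be the set of $Z\in C([0,T];\mathcal E)$ with $\|Z(t)\|\le M$ and $\|Z(t)\|_{H^{1/8}}\le C_{1/8}t^{-1/16}$. It is complete for the norm
$$\|Z\|_{\mathcal B}=\sup_{0<t\le T}\big(\|Z(t)\|+t^{1/16}\|Z(t)\|_{H^{1/8}}\big).$$
On $\mathcal B$, (15) gives $\|\mathcal F(Z(s))-\mathcal F(\tilde Z(s))\|_{H^{-13/8}}\le Cs^{-1/8}\|Z-\tilde Z\|_{\mathcal B}$. Also,
$$\int_0^t\big((t-s)^{-13/16}+t^{1/16}(t-s)^{-7/8}\big)s^{-1/8}\,ds=Ct^{1/16}.$$
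Therefore, if $\tilde\Gamma$ corresponds to the datum $\tilde Z_0$,
$$
\|\Gamma(Z)-\tilde\Gamma(\tilde Z)\|_{\mathcal B}\le C\|Z_0-\tilde Z_0\|+CT^{1/16}\|Z-\tilde Z\|_{\mathcal B}. \tag{19}
$$
Take $M=\|Z_0\|+1$ and $T=T(M)$ small. By (18) and (19), $\Gamma$ is a contraction of $\mathcal B$, which gives a local solution.

By (12) and (18), *every* weak solution bounded by some $M$ belongs to the corresponding set $\mathcal B$. Iterating (19) over short intervals proves uniqueness. It also proves (7) for solutions bounded by $M$.

**Step 2: time regularity.** On compact subintervals of $(0,T)$, $Z$ is bounded in $H^{1/2}$. So $Z_t=LZ+\mathcal F(Z)$ is bounded in $H^{-13/8}$ there.

For small $\tau>0$, let $m(t)=\|Z(t+\tau)-Z(t)\|_{H^{1/8}}$. Start (12) at the times $t_0>0$ and $t_0+\tau$, and subtract. By (15) and (17),
$$m(t)\le C\tau(t-t_0)^{-7/8}+C\int_{t_0}^t(t-s)^{-7/8}m(s)\,ds.$$
Multiply by $(t-t_0)^{7/8}$ and take the supremum over $0<t-t_0\le\varepsilon$. The integral term carries a factor $C\varepsilon^{1/8}$ and can be absorbed, with $\varepsilon$ locally uniform in $t_0$. Hence $m(t)\le C\tau(t-t_0)^{-7/8}$.

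So $Z$ is locally Lipschitz from $(0,T)$ to $H^{1/8}$, and $\eta$ is locally Lipschitz with values in $H^{17/8}\subset W^{1,\infty}$. Choose the representative of $u$ with $u_t=\gamma\Delta h-b^2\eta-N$. Then $u_t$ is locally bounded in both $H^{-2}$ and $\mathcal U$, hence in $L^2$.

**Step 3: energy identity and global existence.** Let $e\in H^{17/8}$ and $f\in L^2$. Use $\Psi(x,y-e(x))$, whose trace is $\psi$, as a competitor in (4). By (5),
$$\mathcal K(\eta+e,u+f)\le\mathcal K(\eta,u)+\langle N,e\rangle+\langle h,f\rangle+\tfrac12\|\nabla e\|_\infty^2\|\Psi_y\|^2+\tfrac12\|f\|^2.$$
Apply this to time increments of both signs. By Step 2, $\mathcal K$ is locally Lipschitz in $t$, and $\mathcal K'=\langle N,h\rangle+\langle h,u_t\rangle$ almost everywhere. Thus
$$E'=\langle b\eta,bh\rangle+\langle N,h\rangle+\langle h,\gamma\Delta h-b^2\eta-N\rangle=-\gamma\|\nabla h\|^2.$$
The pairings are legitimate because $h\in H^{17/8}$ for almost every $t$. Continuity of $E$ gives (6), including $s=0$.

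By Lemma 1, $\|Z(t)\|\le C(E(0))$. The local existence time therefore stays bounded below, and the solution is global. Estimate (7) follows from Step 1. Applying (18) on unit intervals gives the smoothing bound in (C).

**Step 4: formula (2).** For $t>0$ the state lies in $H^{2/3}$. Apply (15) to such a state and its translate by $x_0$:
$$\|\psi(\cdot+x_0)-\psi\|_{\dot H^{1/2}}\le C|x_0|^{13/24},$$
with $C$ depending on $\|Z\|_{H^{2/3}}$. Since $13/24>1/2+1/48$, this bounds $\nabla\psi$ in $H^{1/48}$.

Let smooth states converge to $Z$ in $H^{2/3}$. Then $\nabla\psi_n\to\nabla\psi$ in $H^{-1}$, hence in $L^2$ by interpolation. Also $h_n\to h$ in $L^2$, and $\nabla\eta_n\to\nabla\eta$ uniformly. So (2) passes to the limit in $L^1$.

**Step 5: decay on the torus.** By (8) with $\Theta=1$, $h$ has mean zero. Subtracting a constant from $\eta$ preserves weak solutions, so we may assume that $\eta$ and $u$ have mean zero. From $2\mathcal K=\langle h,u\rangle\le C\|h\|\mathcal K^{1/2}$ we obtain $\mathcal K\le C\|h\|^2\le C\|\nabla h\|^2$.

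Let $Q=\langle u,\eta\rangle$, so that $|Q|\le CE$. By (13),
$$Q'=2\mathcal K-\gamma\langle\nabla h,\nabla\eta\rangle-\|b\eta\|^2-\langle N,\eta\rangle\le C\|\nabla h\|^2-E.$$
For small $\varepsilon>0$, $E+\varepsilon Q$ is comparable to $E$ and satisfies $(E+\varepsilon Q)'\le-\varepsilon E$. This completes the proof of (C).

## 4. Weak solutions without damping

We first show that **$Z_n\rightharpoonup Z$ implies $N_n\to N$ in distributions.** By (5), it suffices to prove that $1_{\Omega_n}\nabla\Psi_n\to1_\Omega\nabla\Psi$ strongly in $L^2(K\times\mathbb R)$ for compact $K\subset\mathbb M$. There are three regions.

- On compact subsets of $\Omega$, Lemma 1(ii) and harmonicity give uniform convergence.
- For large $n$ we have $|\eta_n-\eta|<s$ on $K$. By Lemma 2, the region $\{x\in K,\ y>\eta-s\}$ then contributes at most $Cs$ to the squared norms.
- For $y<-\ell$, $\Psi_n$ is the Poisson extension of $\Psi_n(\cdot,-\ell)$, which is bounded in $\dot H^{1/2}$. Cauchy–Schwarz in $\xi$ gives $|\nabla\Psi_n|\le C|y+\ell|^{-(d+1)/2}$, which is square integrable at $y=-\infty$.

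This proves the claim.

Now let $\gamma_n\downarrow0$, and let $Z_n$ be the damped solutions with datum $Z_0$. They are uniformly bounded in $\mathcal E$ by (6), and uniformly Lipschitz in time with values in $H^{-3}$. By Arzelà–Ascoli, there are a subsequence and a weakly continuous $Z$ such that
$$
Z_n(t_n)\rightharpoonup Z(t)\qquad\text{whenever }t_n\to t. \tag{20}
$$
Lemma 1(ii), the claim and dominated convergence show that $Z$ is a global weak solution with $\gamma=0$. Lower semicontinuity gives $E(t)\le E(0)$. This proves (D), and also existence for $d=1$, $\gamma=0$.

## 5. The nonlinearity when $d=1$

From now on $d=1$. Call a map *regular* if it is bounded and Lipschitz on bounded sets. We use Hardy's inequality, on $\mathbb R$ or $\mathbb Z$, in the form
$$
\Big\|\langle\xi\rangle^{-1}\int_{|\xi'|\le4|\xi|}|F(\xi')|\,d\xi'\Big\|_{L^2_\xi}\le C\|F\|,\qquad\langle\xi\rangle=(1+\xi^2)^{1/2}. \tag{21}
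$$
Let $\kappa(z)=1/z$ on the line and $\kappa(z)=\frac12\cot(z/2)$ on the circle. The Hilbert transform $\mathcal H$ has symbol $-i\operatorname{sgn}\xi$ and kernel $\pi^{-1}\kappa(x-y)$. In kernels, $y$ denotes a second horizontal variable.

For a smooth state, put
$$\zeta(x)=x+i\eta(x),\qquad c=\frac1{1+i\eta_x},\qquad w=\psi_x-ih=(V-i\beta)\zeta'.$$
Formula (2) reads $N=\frac12\operatorname{Re}(cw^2)$.

The function $V-i\beta$ is the boundary value of the holomorphic function $\Psi_x-i\Psi_y\in L^2(\Omega)$. The Cauchy–Plemelj formula therefore gives
$$iw(x)=\frac1\pi\,\mathrm{p.v.}\!\int\zeta'(x)\,\kappa\big(\zeta(x)-\zeta(y)\big)\,w(y)\,dy.$$
The contribution from infinity vanishes along a sequence of contours, by square integrability. Thus $iw-\mathcal Hw=Jw$, where $J$ has kernel
$$\pi^{-1}\big[\zeta'(x)\kappa(\zeta(x)-\zeta(y))-\kappa(x-y)\big].$$
Taking real and imaginary parts, and using (11), gives
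$$
(1+|D|)\rho=\operatorname{Re}Jw,\qquad\psi_x+\mathcal Hh=\operatorname{Im}Jw. \tag{22}
$$

**Lemma 4.** We have $Jf=i\partial_x[\eta,\mathcal H](cf)+J_1f$, where $\eta\mapsto J_1$ is regular from $H^2$ to $\mathcal L(L^2,H^1)$.

*Proof.* It suffices to consider smooth $\eta$. Take the line first, and put $q=\frac{\eta(x)-\eta(y)}{x-y}$. The kernel of $\pi J$ is $iq_x/(1+iq)$. The kernel of $f\mapsto i\pi\partial_x[\eta,\mathcal H](cf)$ is $iq_xc(y)$. Their difference is
$$j=c(y)\,\frac{q_x\,(q-\eta'(y))}{1+iq}.$$
Using $q-\eta'(y)=(x-y)q_y$ and $(x-y)q_{xx}=\eta''(x)-2q_x$, we find
$$\partial_xj=c(y)\left[\frac{(\eta''(x)-2q_x)q_y+q_x^2}{1+iq}-\frac{iq_x^2\,(q-\eta'(y))}{(1+iq)^2}\right].$$

Let $m(x,y)$ be the average of $|\eta'|+|\eta''|$ between $x$ and $y$, and let $m^*(x)=\sup_ym(x,y)$. Since $q=\int_0^1\eta'(y+s(x-y))\,ds$, we have $|q|,|q_x|,|q_y|\le m$. Also $|\eta''|\le m^*$. The Hardy–Littlewood maximal inequality and Hardy's inequality give
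$$\|m^*\|+\sup_x\|m(x,\cdot)\|\le C\|\eta\|_{H^2}.$$
Each term of $j$ and $\partial_xj$ is a product of three factors:

1. a factor linear in $\eta$ and bounded by $Cm^*(x)$;
2. a factor linear in $\eta$ and bounded by $m(x,y)+|\eta'(y)|$;
3. a factor that is a regular function of $\eta\in H^2$ with values in $L^\infty$.

Hence $j$ and $\partial_xj$ are regular functions of $\eta$ with values in $L^2(dx\,dy)$. The Hilbert–Schmidt bound proves the lemma on the line.

On the circle, the kernel of $J_1$ is smooth and periodic, so it suffices to estimate it for $|x|\le\pi$ and $|x-y|\le\pi$. Write $\kappa(z)=1/z+\kappa_0(z)$, with $\kappa_0$ holomorphic for $|\operatorname{Re}z|<2\pi$. The kernel of $\pi J_1$ is $j$, estimated as above, plus
$$\zeta'(x)\kappa_0(\zeta(x)-\zeta(y))-\kappa_0(x-y)-ic(y)\,\partial_x\big[(\eta(x)-\eta(y))\kappa_0(x-y)\big].$$
This extra term and its $x$-derivative have the form $A_0+A_1\eta''(x)$, where $A_0,A_1$ are regular with values in $L^\infty$. They too are regular with values in $L^2(dx\,dy)$. ∎

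Next we estimate the commutator. The Fourier transform of $[\eta,\mathcal H]f$ is a constant times
$$\int(\operatorname{sgn}\xi-\operatorname{sgn}\xi')\,\hat\eta(\xi-\xi')\hat f(\xi')\,d\xi'.$$
The integrand vanishes unless
$$
|\xi-\xi'|=|\xi|+|\xi'|. \tag{23}
$$
For $g=\partial_x[\eta,\mathcal H]f$, Cauchy–Schwarz and (21) therefore give
$$\|\langle\xi\rangle\hat g\|_{L^\infty}\le C\|\eta\|_{H^2}\|f\|,$$
$$\|\hat g\|_{L^1}\le C\int|\xi_1\hat\eta(\xi_1)|\int_{|\xi'|\le|\xi_1|}|\hat f(\xi')|\,d\xi'\,d\xi_1\le C\|\eta\|_{H^2}\|f\|.$$
Let $\mathcal A=\{g:\hat g\in L^1\}$. Together with Lemma 4, these bounds show that
$$
\eta\mapsto J\ \text{ is regular from }H^2\text{ to }\mathcal L(L^2,\,H^{1/4}\cap\mathcal A). \tag{24}
$$

**Lemma 5.** The maps $Z\mapsto h$ and $Z\mapsto w$ are regular from $\mathcal E$ to $L^2$. Formulas (2) and (22) hold for every state. Moreover,
$$w=-(\mathcal H+i)a^{1/2}Z_2+r,$$
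where $Z\mapsto r$ is regular from $\mathcal E$ to $\mathcal A$.

*Proof.* Take two smooth states and let $\delta=\|Z-\tilde Z\|$. Since $H^2\subset W^{1,\infty}$, (9) and (14) give $\|w\|\le C$ and $\|h-\tilde h\|\le C\delta$. Put
$$g=(\psi-\tilde\psi)_x+\mathcal H(h-\tilde h).$$
As $\psi=u-h$, we have $\|g\|_{H^{-1}}\le C\delta$. By (22) and (24),
$$\|g\|_{H^{1/4}}\le C(\delta+\|w-\tilde w\|)\le C(\delta+\|g\|).$$
The inequality $\|g\|\le\varepsilon\|g\|_{H^{1/4}}+C_\varepsilon\|g\|_{H^{-1}}$ now gives $\|g\|\le C\delta$. Hence $\|w-\tilde w\|\le C\delta$. Density and Lemma 1 extend these bounds, and formulas (2) and (22), to all states.

By (11), $h=a^{1/2}Z_2+\rho$ and $\psi_x=-\mathcal Ha^{1/2}Z_2-\rho_x$. So
$$r=-(\partial_x+i)(1+|D|)^{-1}\operatorname{Re}Jw,$$
and (24) applies. ∎

If $c$ is any function in $\mathbb C+H^1$, then $\hat c$ is a finite measure. Put $\|c\|_*=\int|\hat c|+\|c_x\|$. For a bounded Borel symbol $\sigma$, define
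$$\widehat{\mathcal T(c,f,g)}(\xi)=\int_{\xi_0+\xi_1+\xi_2=\xi}\sigma(\xi_0,\xi_1,\xi_2)\,\hat c(\xi_0)\hat f(\xi_1)\hat g(\xi_2).$$
Young's inequality gives
$$
\|\widehat{\mathcal T(c,f,g)}\|_{L^\infty}\le C\|c\|_*\|f\|\,\|g\|,\qquad\|\mathcal T(c,f,g)\|\le C\|c\|_*\|f\|\,\|g\|_{\mathcal A}. \tag{25}
$$

**Proposition 6.** With $c=(1+i\eta_x)^{-1}$, each component of $\mathcal F(Z)$ is a finite sum of terms $\mathcal T(c,Z_i,Z_j)$ and $\mathcal T(\bar c,Z_i,Z_j)$, plus a regular map $\mathcal E\to L^2$. The symbols do not depend on $Z$, and all bounds are uniform for $\gamma\in[0,1]$.

*Proof.* By (22), $\mathcal F$ is obtained by applying bounded multipliers to $\operatorname{Re}\langle D\rangle Jw$ and $\operatorname{Re}(cw^2)$. By Lemma 4,
$$\langle D\rangle Jw=\mathcal T(c,Z_1,w)+\langle D\rangle J_1w.$$
The symbol here is bounded, because $\langle\xi\rangle|\xi|\le Cb(\xi_1)$ on its support, by (23). The term $\langle D\rangle J_1w$ is regular into $L^2$.

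Now substitute the formula for $w$ from Lemma 5 into $\mathcal T(c,Z_1,w)$ and $cw^2$. By (25), every term containing $r$ is regular into $L^2$. The remaining terms and their complex conjugates have the stated form, since $Z$ is real. ∎

## 6. A normal form estimate uniform in the damping

Let $0\le\gamma\le1$. The eigenvalues of $L$ are
$$\lambda_\pm=\omega\Big(-\frac{\gamma\vartheta}2\pm i\sqrt{1-\frac{\gamma^2\vartheta^2}4}\Big),\qquad\operatorname{Re}\lambda_\pm\le0,\qquad|\lambda_\pm|=\omega.$$
The spectral projections $P_\pm(\xi)$ of $\left(\begin{smallmatrix}0&1\\-1&-\gamma\vartheta\end{smallmatrix}\right)$ are uniformly bounded. For $|\xi|\ge1$,
$$
\xi^2-|\xi|\le\omega(\xi)\le\xi^2. \tag{26}
$$

**Lemma 7.** Let $0<T\le1$ and $\lambda_1,\lambda_2,\lambda_3\in\{\lambda_+,\lambda_-\}$. Suppose that $\partial_tf_j=\lambda_jf_j+g_j$ on $[0,T]$ for $j=1,2$. Let $c(t)$ be a fixed constant plus an $H^1$ function. Put
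$$\|f_j\|_Y=\sup_t\|f_j\|+\|\hat g_j\|_{L^\infty_tL^2_\xi+L^\infty_{t,\xi}},\qquad\|c\|_{\mathcal C}=\sup_t\|c\|_*+\|c_t\|_{L^\infty_tH^{-1}}.$$
Then, for $0\le t\le T$,
$$\Big\|\int_0^te^{(t-s)\lambda_3}\,\mathcal T(c,f_1,f_2)(s)\,ds\Big\|\le CT^{3/4}\|c\|_{\mathcal C}\|f_1\|_Y\|f_2\|_Y,$$
where $C$ depends only on $\sup|\sigma|$.

*Proof.* Normalize the three norms to one. Test against $f_3$ with $\|f_3\|=1$ and $\hat f_3$ bounded and compactly supported. With $\xi_3=\xi_0+\xi_1+\xi_2$, we must bound the absolutely convergent integral
$$\int_{\xi_0,\xi_1,\xi_2}\sigma\,\overline{\hat f_3(\xi_3)}\int_0^tW(s)\,ds,\qquad W(s)=e^{(t-s)\lambda_3(\xi_3)}\,\hat c(s,\xi_0)\hat f_1(s,\xi_1)\hat f_2(s,\xi_2).$$
For fixed $\xi_0$ and $\{j,k,l\}=\{1,2,3\}$, we will repeatedly use
$$
\iint|F_1(\xi_1)F_2(\xi_2)F_3(\xi_3)|\,d\xi_1\,d\xi_2\le\|F_j\|_{L^1}\|F_k\|\,\|F_l\|. \tag{27}
$$
Let $n_1\ge n_2\ge n_3$ be $|\xi_1|,|\xi_2|,|\xi_3|$ in decreasing order, and let $\Lambda=4T^{-1/2}$.

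*Region I: $n_3\le\max(\Lambda,4|\xi_0|)$.* Apply (27), placing the factor with the smallest frequency in $L^1$. At each time the contribution is at most a constant times
$$\sum_{j=1}^3\Big(\int_{|\xi|\le\Lambda}|\hat f_j|+\int_{|\xi_0|>1}|\hat c(\xi_0)|\int_{|\xi|\le4|\xi_0|}|\hat f_j(\xi)|\,d\xi\,d\xi_0\Big)\le C\Lambda^{1/2}.$$
Here we used (21) and $\|c_x\|\le1$. So Region I contributes at most $CT\Lambda^{1/2}$.

*Region II: $n_3>\max(\Lambda,4|\xi_0|)$.* Some signed sum of $n_1,n_2,n_3$ equals $\xi_0$. Every signed sum other than $\pm(n_1-n_2-n_3)$ has modulus at least $n_3$. Hence $n_1-n_2\ge\frac34n_3$, and
$$n_1^2-n_2^2-n_3^2\ge\tfrac34n_3(n_1+n_2)-n_3^2\ge\tfrac12n_1n_3.$$
By (26) and $n_3\ge4$, the phase $\Phi=\lambda_1(\xi_1)+\lambda_2(\xi_2)-\lambda_3(\xi_3)$ satisfies
$$|\Phi|\ge\omega(n_1)-\omega(n_2)-\omega(n_3)\ge\tfrac12n_1n_3-n_1\ge\tfrac14n_1n_3.$$
The Fourier transforms are absolutely continuous in time for almost every frequency. On the line, the atom of $\hat c$ at zero is constant in time. We may therefore integrate by parts:
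$$\int_0^tW\,ds=\frac{W(t)-W(0)}\Phi-\frac1\Phi\int_0^te^{(t-s)\lambda_3}\big(\hat c_t\hat f_1\hat f_2+\hat c\,\hat g_1\hat f_2+\hat c\,\hat f_1\hat g_2\big)\,ds.$$
There are three kinds of terms.

(a) *Boundary terms and the $L^2$ parts of $g_1,g_2$.* Use $|\Phi|^{-1}\le4n_3^{-2}$, inequality (27), and
$$\int_{|\xi|>\Lambda}\xi^{-2}|F|\le C\Lambda^{-3/2}\|F\|.$$
These terms contribute at most $C\Lambda^{-3/2}$.

(b) *The $L^\infty$ part of $\hat g_1$.* For fixed $\xi_0$ we must bound
$$\iint_{\rm II}\frac{|\hat f_2(\xi_2)\hat f_3(\xi_3)|}{n_1n_3}\,d\xi_1\,d\xi_2.$$
Where $n_3=|\xi_1|$, use $n_1n_3\ge\xi_1^2$ and (27). Elsewhere $n_1n_3\ge|\xi_2\xi_3|$, and we integrate in the variables $\xi_2,\xi_3$ by Cauchy–Schwarz. Both parts are at most $C\Lambda^{-1}$. The term with $\hat g_2$ is symmetric. These terms contribute at most $CT$.

(c) *The term with $c_t$.* By (27), at each time it is at most a constant times
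$$\sum_{j=1}^3\int_{|\xi|>\Lambda}\frac{|\hat f_j(\xi)|}{\xi^2}\int_{|\xi_0|\le|\xi|}|\hat c_t(\xi_0)|
\le C\sum_{j=1}^3\int\frac{|\hat f_j(\xi)|}{\langle\xi\rangle}\int_{|\xi_0|\le|\xi|}\frac{|\hat c_t(\xi_0)|}{\langle\xi_0\rangle}\le C,$$
by (21). It contributes at most $CT$.

The total is at most $C(T\Lambda^{1/2}+\Lambda^{-3/2}+T)\le CT^{3/4}$. ∎

## 7. Proof of (A) and (B) for $d=1$

**Uniqueness and uniform stability.** Let $\gamma\in[0,1]$ and $T\le1$. Let $Z,\tilde Z$ be any two weak solutions on $[0,T]$ bounded by $M$, and set $\delta=\sup_t\|Z-\tilde Z\|$.

We have $(\partial_t-\lambda_\pm)P_\pm Z=P_\pm\mathcal F(Z)$. By Proposition 6 and the first bound in (25), componentwise,
$$\|P_\pm Z\|_Y+\|P_\pm\tilde Z\|_Y\le C,\qquad\|P_\pm(Z-\tilde Z)\|_Y\le C\delta.$$
For $c=(1+i\eta_x)^{-1}$ we have $c_t=-ic^2h_x$ in $H^{-1}$. To see this, mollify $\eta_t=h$ in $x$ and pass to the limit, using that multiplication is continuous from $(\mathbb C+H^1)\times H^{-1}$ to $H^{-1}$. Lemma 5 then gives
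$$\|c\|_{\mathcal C}+\|\tilde c\|_{\mathcal C}\le C,\qquad\|c-\tilde c\|_{\mathcal C}\le C\delta.$$

Insert Proposition 6 into (12), writing $Z=P_+Z+P_-Z$ and $S(t)=\sum_\pm e^{t\lambda_\pm}P_\pm$. The outer projections are absorbed into the symbols. By trilinearity, each trilinear term in the difference of the two equations contains one of the differences just estimated. Lemma 7 bounds these terms, and the regular remainder contributes at most $CT\delta$. Hence
$$\delta\le\|Z(0)-\tilde Z(0)\|+CT^{3/4}\delta,$$
with $C$ depending only on $M$.

Taking $T=T(M)$ small and iterating proves uniqueness among all weak solutions. The solutions of Sections 3 and 4 satisfy $E(t)\le E(0)$, so iteration also proves (7) uniformly for $\gamma\in[0,1]$. Section 3 covers $\gamma\in[1,\gamma_0]$.

**Continuity and energy conservation for $\gamma=0$.** The same estimate for a single solution gives
$$\|Z(t)-S(t-s)Z(s)\|\le C(t-s)^{3/4},\qquad 0\le t-s\le1.$$
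Since $S$ is now a strongly continuous unitary group, $Z$ is continuous in $\mathcal E$.

By Section 4 and uniqueness, applied from each starting time, $E$ is nonincreasing along every weak solution. The reversed path $(\eta,-u)(T-t)$ is also a weak solution. Hence $E$ is constant. Formula (2) holds by Lemma 5. This completes the proof of (A).

**Vanishing damping.** Let $\gamma_n\downarrow0$ and $t_n\to t$. Let $Z_n$ be the damped solutions and $Z$ the undamped solution, all with datum $Z_0$. By (20) and uniqueness, $Z_n(t_n)\rightharpoonup Z(t)$. Write $(\eta_n,u_n)$ and $(\eta,u)$ for these states.

By Lemma 1, the triples $(b\eta_n,1_{\Omega_n}\nabla\Psi_n,h_n)$ converge weakly to $(b\eta,1_\Omega\nabla\Psi,h)$. Their squared norms are at most $2E(0)$, which is the squared norm of the limit. So they converge strongly, and in particular $\eta_n\to\eta$ in $H^2$.

By Lemma 1(ii), the triples associated with $(\eta_n,u)$ converge strongly to the same limit. Linearity in $u$ gives $\mathcal K(\eta_n,u_n-u)\to0$, so $u_n\to u$ in $\mathcal U$. Thus $Z_n(t_n)\to Z(t)$ whenever $t_n\to t$. As $Z$ is continuous, the convergence is uniform on $[0,T]$. This proves (B) and completes the proof of the theorem. ∎

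**Remark.** The paper [AKT] allows any gravity constant $g\ge0$, so that $1+\Delta^2$ becomes $g+\Delta^2$. This only adds a bounded linear map $\mathcal E\to L^2$ to $\mathcal F$. The uniqueness proof above therefore covers their weak solutions for every $g\ge0$.
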